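\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\JJ}{\mathcal J}
\newcommand{\II}{\mathcal I}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\MM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Non-uniqueness under a localised forcing]{Non-uniqueness of a stationary measure for the 2D Navier--Stokes system driven by a localised stochastic forcing}
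\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the two-dimensional Navier--Stokes system on a torus can have several stationary measures when the whole force, a deterministic field plus a white noise, is supported in an arbitrarily small disc. The noise may be autonomous, or it may be a single Brownian motion with a time-periodic profile. This follows from a general theorem: if a steady flow attracts all mirror-symmetric flows and is unstable to non-symmetric perturbations, then a small symmetric localised noise does not restore the symmetry. The proof rests on a small-ball estimate for the non-symmetric part of a solution, which is derived from Carleman inequalities.
\end{abstract}

\maketitle

\section{Introduction}
On the torus $\T=\R^2/(2\pi L\Z\times2\pi\Z)$, consider the Navier--Stokes system
\begin{equation}\label{ns}
\p_tu+\langle u,\nabla\rangle u-\nu\Delta u+\nabla p=f(x)+\e\sum_{j}\dot\beta_j(t)f_j(t,x),\qquad \operatorname{div}u=0.
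\end{equation}
Here $\nu,\e>0$, the $\beta_j$ are independent Brownian motions, and the fields $f_j$ are either independent of time (the \emph{autonomous} case) or $1$-periodic. All forces have zero mean. The mean velocity is therefore conserved, and we fix it once and for all to be $(V,0)$. The vorticity $\omega=\operatorname{curl}u$ satisfies
\begin{equation}\label{vort}
\p_t\omega-\nu\Delta\omega+V\p_1\omega+\{\Delta^{-1}\omega,\omega\}=h+\e\,\p_tW,\qquad W(t)=\sum_j\int_0^tg_j\,d\beta_j,
\end{equation}
where $h=\operatorname{curl}f$, $g_j=\operatorname{curl}f_j$, and $\{a,b\}=\p_1a\,\p_2b-\p_2a\,\p_1b$. This equation defines a Feller process in the space $H$ of square-integrable functions with zero mean; see Chapter~2 in~\cite{KS}. We call a probability measure on $H$ \emph{stationary} if it is preserved by the evolution over one period or, in the autonomous case, over any time. At least one such measure exists. We ask whether a noise localised in space makes it unique.

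For the Burgers equation the answer is positive. Shirikyan~\cite{S16} proved that two Brownian motions acting on a subinterval give a unique and mixing stationary measure, whatever the viscosity and the deterministic force. We show that the answer for the Navier--Stokes system can be negative. On a sufficiently long torus, for any $\nu>0$ and any disc $D$, we construct $V$ and forces $f,f_j$ supported in $D$ for which \eqref{vort} has two mutually singular stationary measures. One of them is carried by mirror-symmetric flows, and the other gives these flows zero mass. The precise statements are in Section~\ref{s21}, and the proofs occupy Section~\ref{s3}.

Most earlier work on degenerate noise concerns uniqueness. Hairer and Mattingly~\cite{HM} proved it for noises acting on a suitable finite set of Fourier modes. For localised noises, exponential mixing was obtained in~\cite{S15} for a bounded force, and by Liu, Xiang and Zhang for a force generated by a stochastic heat equation~\cite{LXZ2} and for the white-forced Allen--Cahn equation~\cite{LXZ1}. Exponential rates for Burgers-type equations can be found in~\cite{DR,DS}. In the opposite direction, Hairer and Mattingly conjectured that several stationary measures appear at small viscosity when the noise leaves a proper subspace invariant~\cite[Remark~2.4]{HM}. Transitions of this kind were established for the Lorenz systems~\cite{CH,BBP} and, by Hairer and Stacy~\cite{HS}, for Galerkin truncations of the Navier--Stokes system. The general framework is that of stochastic persistence~\cite{Ben,FS}, from which we take the use of the logarithm of the distance to the invariant subspace. As is pointed out in~\cite{HS}, the obstacle in infinite dimension is to bound the frequency of the transverse component. The idea that noise provides such a bound by moving energy to low modes is due to Hairer and Rosati~\cite{HR}. It was developed in~\cite{HPRY} for linear equations driven by a non-degenerately forced Navier--Stokes flow; see also~\cite{LLL,PR}. Here we obtain such a bound for the nonlinear problem and for a noise that vanishes outside a small disc. We know of no earlier non-uniqueness result for the Navier--Stokes system with a localised white noise. Our theorems do not cover an autonomous noise of finite dimension, and in particular they do not settle the conjecture of~\cite{HM} in its original form.

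\subsection*{Notation}
$H^s$ is the Sobolev space of zero-mean functions on $\T$, with the norm $\|a\|_s=\|(-\Delta)^{s/2}a\|$, where $\|\cdot\|$ is the $L^2$ norm. We fix $m=10$. The pairing $\langle a,b\rangle=\int ab\,dx$ is bilinear also for complex functions, and a star denotes the transposed operator.

$H_o$ and $H_e$ are the subspaces of functions in $H$ that are odd and even in $x_2$, respectively. Mirror-symmetric flows are those with $\omega\in H_o$. We always write $\omega=v+w$ with $v\in H_o$ and $w\in H_e$, so that $\|w\|=\operatorname{dist}(\omega,H_o)$. If $\phi$ is supported in $\{0<x_2<\pi\}$, then $\tilde\phi$ is its odd extension. We set
$$
A=\nu\Delta-V\p_1,\qquad B(a,b)=B_ab=\{\Delta^{-1}a,b\}+\{\Delta^{-1}b,a\}.
$$
Positive constants $C,c,C_i$ may depend on $\nu,L,V,h,g_j$. They do not depend on $\e$, on the initial data, or on the parameter $T$ used below.

\section{Main result}
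\subsection{The result}\label{s21}
We assume throughout that $h\in H_o$ is smooth and that $g_j:\R\to H_o\cap H^{m+2}$ are continuous and $1$-periodic, with $\sum_j\sup_t\|g_j(t)\|_{m+2}^2<\infty$. Then $H_o$ is invariant for \eqref{vort} and carries a stationary measure. We impose two conditions on the equation with $\e=0$.
\begin{description}
\item[(S)] There is a steady state $\bar\omega\in H_o$ attracting all bounded subsets of $H_o$, and the spectrum of $\LL=A-B_{\bar\omega}$ in $H_o$ lies in the open left half-plane.
\item[(U)] The operator $\LL$ has an eigenvalue with positive real part in $H_e$.
\end{description}

A path $\zeta$ is said to be \emph{admissible on an interval $J$} if $\zeta(t)=\int_0^t\sum_jc_j(s)g_j(s)\,ds$ for some $(c_j)\in L^2(\R_+,\ell^2)$ vanishing outside $J$. The norm of $(c_j)$ is the \emph{cost} of $\zeta$. The third condition says that the noise can imitate, at a polynomial cost, any smooth stress applied in a small disc.
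\begin{description}
\item[(N)] There are an open disc $G$ with $\bar G\subset\{0<x_2<\pi\}$ and an integer $n$ with the following property. For any $\phi\in C_0^\infty((0,1)\times G)$ with $\|\phi\|_{C^n}\le1$, any $i,j\in\{1,2\}$, and any $\delta\in(0,\frac12]$, there is a path $\zeta$, admissible on $[0,1]$ and of cost at most $\delta^{-n}$, such that
$$
\sup_{t\ge0}\Bigl\|\zeta(t)-\int_0^t\widetilde{\p_i\p_j\phi}\,ds\Bigr\|_{m+2}\le\delta .
$$
\end{description}

\begin{theorem}\label{t1}
Assume {\rm(S)}, {\rm(U)}, and {\rm(N)}. There is $\e_0>0$ such that, for $0<\e\le\e_0$ and any $\omega_0\in H\setminus H_o$, the solution of \eqref{vort} issued from $\omega_0$ satisfies
\begin{equation}\label{pers}
\lim_{\delta\to0}\ \limsup_{t\to\infty}\ \frac1t\int_0^t\IP\bigl\{\operatorname{dist}(\omega(s),H_o)\le\delta\bigr\}\,ds=0 .
\end{equation}
Moreover, \eqref{vort} has stationary measures $\mu_0$ and $\mu_1$ with $\mu_0(H_o)=1$ and $\mu_1(H_o)=0$.
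\end{theorem}

All three conditions can be met by forces with an arbitrarily small support.

\begin{theorem}\label{t2}
There is an absolute constant $L_0$ with the following property. Let $L\ge L_0$, let $\nu>0$, and let $D\subset\T$ be an open disc centred at the origin. Then one can find $V\in\R$ and zero-mean vector fields $f$, $f_j$ supported in $D$ such that {\rm(S)}, {\rm(U)}, and {\rm(N)} hold. The noise can be chosen in either of the forms
$$
\sum_{j=1}^\infty\dot\beta_j(t)f_j(x),\qquad \dot\beta_1(t)f_1(t,x).
$$
In particular, for all small $\e>0$, system \eqref{ns} has at least two stationary measures with the mean velocity $(V,0)$.
\end{theorem}

\begin{remark}
Theorem~\ref{t1} also applies to the Kolmogorov flow, for which $V=0$, $L>1$, and $\bar\omega=R\sin x_2$, at every sufficiently large Reynolds number $R/\nu$. Since $\sin x_2$ spans the first eigenspace of $-\Delta$ in $H_o$, Marchioro's argument~\cite{Mar} gives (S), while (U) is the Meshalkin--Sinai instability~\cite{MS}.
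\end{remark}

\subsection{Scheme of the proof of Theorem~\ref{t1}}\label{s22}
\emph{Step~1. The transverse equation.} The even part of a solution satisfies
\begin{equation}\label{weq}
\p_tw=Aw-B(v,w).
\end{equation}
Define its frequency and its logarithmic decay by
$$
\NN(t)=\frac{\|w(t)\|_1^2}{\|w(t)\|^2},\qquad X(s,t)=\log\frac{\|w(s)\|}{\|w(t)\|}.
$$
Let $\gamma>0$ be the largest real part of an eigenvalue of $\LL$ in $H_e$. Near $H_o$, the function $v$ is close to $\bar\omega$ most of the time, so $w$ ought to grow at the rate $\gamma$. However, a Gaussian noise is unbounded. Its rare excursions can push $w$ towards stable directions, where the rate of decay is arbitrarily large. The task is to bound the resulting loss.

\smallskip
\emph{Step~2. Small-ball estimate.} We prove that, if the solution is close to $\bar\omega$ and the noise is small on $[k,k+T+1]$, then
\begin{equation}\label{key}
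X(k,k+T+1)\le-\gamma T+C\bigl(\NN(k)+\log(T/\e)+Y\bigr),
\end{equation}
where $Y$ has an exponential tail. To this end, we regard an unstable component of $w$ at the final time as a function of the noise. If certain second derivatives of this function are small, then $w$ is small in a part of $G$ and hence, by a Carleman estimate, everywhere. Otherwise the function itself is unlikely to be small.

\smallskip
\emph{Step~3. Bound for the frequency.} The quantity $X$ controls the time integral of $\NN$, and the constant in \eqref{key} is independent of $T$. Hence, for a large fixed $T$, a high frequency is halved within time $T$. We deduce that $\NN$ is of order $|\log\e|$.

\smallskip
\emph{Step~4. Persistence.} We use \eqref{key} again, now with $T$ of order $\log^2\e$. The first term dominates, so $\log\|w\|$ grows on average near $H_o$. This is incompatible with spending a positive fraction of time there.

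\section{Proof of the main result}\label{s3}
\subsection{A priori estimates}
There are $c_0,C_0>0$ such that, for $\e\le1$ and $0<q\le c_0\e^{-2}$,
\begin{align}
\E\exp\bigl(q\|\omega(t)\|^2\bigr)&\le\exp\bigl(q(e^{-c_0t}\|\omega_0\|^2+C_0)\bigr),\label{e1}\\
\E\exp\Bigl(q\nu\int_0^t\|\omega\|_1^2\,ds\Bigr)&\le\exp\bigl(q(\|\omega_0\|^2+C_0t)\bigr).\label{e2}
\end{align}
Indeed, Ito's formula gives $d\|\omega\|^2\le(C-\frac32\nu\|\omega\|_1^2)\,dt+dM$ with $d\langle M\rangle\le C\e^2\|\omega\|^2dt$, and one applies the exponential supermartingale inequality to $e^{-c_0(t-s)}\|\omega(s)\|^2$ and $\|\omega(s)\|^2$. Both estimates hold also for $\e=0$.

We need two more standard facts; see Chapter~2 in~\cite{KS}, where the proofs are unaffected by the dependence of $g_j$ on time. First, for every $\omega_0\in H$,
\begin{equation}\label{e3}
\sup_{t\ge1}\E\|\omega(t)\|_1^8<\infty .
\end{equation}
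Second, one may replace $\e W$ in \eqref{vort} by any $\xi\in C([0,t],H^{m+2})$ with $\xi(0)=0$, and the following property holds.
\begin{description}
\item[Continuity] The map $(\omega_0,\xi)\mapsto\omega$ from $H\times C([0,t],H^{m+2})$ to $L^2(0,t;H^1)\cap C([1,t],H^m)$ is Lipschitz on bounded sets.
\end{description}

The next lemma is the classical estimate for the Dirichlet quotient~\cite{BT}.

\begin{lemma}\label{l1}
If $\omega_0\in H^1\setminus H_o$, then $w(t)\ne0$ for all $t\ge0$, and
\begin{gather}
\NN(t)\le\NN(s)\exp\Bigl(C_1\int_s^t\|v\|_1^2\,dr\Bigr)\quad\text{for }s\le t,\label{d1}\\
\Bigl|\frac d{dt}\log\|w\|+\nu\NN\Bigr|\le\frac\nu2\NN+C\|v\|_1^2.\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
Since $\|\nabla\Delta^{-1}a\|_{L^\infty}\le C\|a\|_1$, we have $\|B(v,w)\|\le C\|v\|_1\|w\|_1$. As long as $w\neq0$, this gives \eqref{d2}, and also
$$
\tfrac12\|w\|^2\dot\NN=-\nu\|(\Delta+\NN)w\|^2+\langle B(v,w),(\Delta+\NN)w\rangle\le C\|v\|_1^2\|w\|_1^2,
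$$
which implies \eqref{d1}. By these two bounds, $w$ cannot vanish in finite time.
\end{proof}

From now on $\e$ is small. By \eqref{e2}, there is $C_2$ such that
\begin{equation}\label{e4}
\Bigl\|\exp\Bigl(C_1\int_0^t\|\omega\|_1^2\,ds\Bigr)\Bigr\|_{L^{16}(\IP)}\le e^{C_2(\|\omega_0\|^2+t)}.
\end{equation}
Put $\kappa=C_2+2$ and $\Psi(t)=\NN(t)\exp(\kappa\|\omega(t)\|^2)$. Since $\NN\ge c$, Lemma~\ref{l1} yields
\begin{equation}\label{crude}
\|X(0,t)\|_{L^2(\IP)}\le e^{C(t+1)}\Psi(0).
\end{equation}

\subsection{Small-ball estimate}
For a path $\xi$ on $[0,T]$, we write $|\xi|=\sup_t\|\xi(t)\|_{m+2}$.

\begin{proposition}\label{p1}
There are $a,K\ge1$ with the following property. Let $T\ge2$, $0<\e\le1$, and $0<s\le\min(\e,T^{-1})$. If $\|v_0-\bar\omega\|_m<T^{-a}$ and $0<\|w_0\|_m<T^{-a}e^{-\gamma T}$, then
$$
\IP\bigl\{|\e W|<T^{-a},\ \|w(1)\|\ge s\|w_0\|_m,\ \|w(T)\|\le s^Ke^{\gamma T}\|w_0\|_m\bigr\}\le s .
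$$
\end{proposition}

The proof exploits the fact that the transposed nonlinearity becomes local once the Laplacian is applied to it. Indeed, $B_{\Delta\psi}^*p=\{p,\psi\}-\Delta^{-1}\{p,\Delta\psi\}$, whence
\begin{equation}\label{local}
\Delta B_{\Delta\psi}^*p=\{\Delta p,\psi\}+2\sum_{i=1}^2\{\p_ip,\p_i\psi\}=\JJ p\cdot\II\psi,
\end{equation}
where
\begin{align*}
\JJ p&=\bigl(\p_1\Delta p,\ \p_2\Delta p,\ (\p_1^2-\p_2^2)p,\ \p_1\p_2p\bigr),\\
\II\psi&=\bigl(\p_2\psi,\ -\p_1\psi,\ 2\p_1\p_2\psi,\ 2(\p_2^2-\p_1^2)\psi\bigr).
\end{align*}
Fix $\lambda$ with $\operatorname{Re}\lambda=\gamma$ and a smooth even complex function $\ell\ne0$ of zero mean with $\LL^*\ell=\lambda\ell$. The following two lemmas are proved in Section~\ref{s36}.

\begin{lemma}\label{l2}
There are $x_0\in G$ and real functions $\psi_1,\dots,\psi_4\in C_0^\infty(G)$ such that, with $a_i=\Delta\tilde\psi_i$, the vectors $\JJ(B_{a_i}^*\ell)(x_0)$ form a basis of $\mathbb C^4$.
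\end{lemma}

\begin{lemma}\label{l3}
Let $\CC\subset(0,1)\times\T$ be a non-empty open set. If $\|v(t)\|_m\le\|\bar\omega\|_m+1$ and $\p_tz=Az-B(v,z)$ on $[0,1]$, then
$$
\|z(1)\|\le C_\CC\bigl(\|z\|_{L^2(\CC)}+\|\nabla\Delta^{-1}z\|_{L^2(\CC)}\bigr).
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p1}]
Since $T\ge2$, constant factors can be absorbed in powers $T^C$.

\smallskip
\emph{Step~1. An analytic functional.} Write $v=\bar\omega+y$ and $w=rz$, where $r=\|w_0\|_m$. With an odd path $\xi$ in place of $\e W$, equation \eqref{vort} becomes
\begin{equation}\label{sys}
\p_t(y-\xi)=\LL y-\tfrac12B(y,y)-\tfrac12r^2B(z,z),\qquad \p_tz=\LL z-B(y,z).
\end{equation}
We treat $y_0,z_0,\xi,r$ as independent complex variables and set
$$
\varpi=\max\{\|y_0\|_m,\ |\xi|,\ |r|e^{\gamma T}\}.
$$
The operator $\LL$ is sectorial and has compact resolvent. Hence there is $d\ge0$ such that, for $k\in\{m-1,m\}$, the norm of $e^{t\LL}:H^k\to H^m$ is at most $Ct^{(k-m)/2}e^{-ct}$ on odd functions and at most $Ct^{(k-m)/2}(1+t)^de^{\gamma t}$ on even ones. Also, $B$ is continuous from $H^m\times H^m$ to $H^{m-1}$. By Duhamel's formula, the functions $y$ and $\hat z=e^{-\gamma t}z$ thus solve a fixed point problem in $C([0,T],H^m)$:
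$$
y=y^0+\mathcal Q_1(y,y)+(re^{\gamma T})^2\mathcal Q_2(\hat z,\hat z),\qquad \hat z=z^0+\mathcal Q_3(y,\hat z).
$$
Here $y^0$ and $z^0$ are linear in $(y_0,\xi)$ and $z_0$, and the $\mathcal Q_i$ are bilinear. For $z_0$ in any fixed ball of $H^m$, we have $\|y^0\|\le M\varpi$, $\|z^0\|\le M$, and $\|\mathcal Q_i\|\le M$, with $M=T^C$. If $\varpi<(16M^2)^{-1}$, the right-hand side is a contraction of the set $\{\|y\|\le(8M)^{-1},\ \|\hat z\|\le2M\}$ for the norm $\max(8M^2\|y\|,\|\hat z\|)$. The solution is therefore holomorphic in the data, and $\sup_t\|y(t)\|_m\le2M\varpi\le1$.

Now let $\|z_0\|_m=1$. The second equation in \eqref{sys} gives $\|z(t)\|_m\le C$ on $[0,1]$. Hence, for $\varpi<T^{-C}$, the same construction applies on $[1,T]$, with the data $(y(1),z(1))$. Define
$$
F=e^{-\lambda T}\langle\ell,z(T)\rangle .
$$
By Cauchy's inequalities, there is $a'$ such that, for $\varpi<T^{-a'}$, the derivatives of $F$ in $\xi$ of order at most three are bounded by $T^C$. The same holds when $F$ is regarded as a function of $y(1)$, $z(1)$, and the increments of $\xi$ on $[1,T]$.

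\smallskip
\emph{Step~2. The transposed system.} Let $\zeta$ be an odd path that vanishes on $[0,1]$ and is constant for $t\ge2$. The derivative $\p_\zeta F$ depends on the past only through $(y(1),z(1))$. Let $(P(1),Q(1))\in H^{-m}\times H^{-m}$ be its gradient in these variables, with $P$ odd and $Q$ even. For $t<1$, define $P$ and $Q$ by the transpose of the linearisation of \eqref{sys}:
\begin{equation}\label{adj}
-\p_tP=A^*P-B_v^*P-B_z^*Q,\qquad -\p_tQ=A^*Q-B_v^*Q-r^2B_z^*P .
\end{equation}
For a smooth odd path $\chi$ with $\chi(0)=0$ that is constant for $t\ge1$, duality gives
\begin{equation}\label{dual}
\p_\chi\p_\zeta F=\int_0^1\langle P,\p_t\chi\rangle\,dt .
\end{equation}
On $[0,1]$, the operators $B_v^*$ and $B_z^*$ act from $H^\sigma$ to $H^{\sigma-1}$ for $|\sigma|\le m-1$, with norms bounded independently of $T$. By parabolic smoothing, on any fixed closed interval $J\subset(0,1)$ we have
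\begin{equation}\label{reg}
\|P\|_8+\|Q\|_8+\|\p_tP\|_6+\|\p_tQ\|_6\le T^C|\zeta| .
\end{equation}
Moreover, $Q\in C(J,H^8)$ is holomorphic in $(y_0,\xi,r)$.

\smallskip
\emph{Step~3. Choice of four directions.} Denote by $Q^\zeta$ the function $Q$ at $\varpi=0$. Since $\frac d{dt}\bigl(e^{-\lambda t}\langle\ell,z\rangle\bigr)=-e^{-\lambda t}\langle B_y^*\ell,z\rangle$, we have
$$
Q^\zeta(t)=-\int_1^Te^{-\lambda t'}e^{(t'-t)\LL^*}B^*_{y^\zeta(t')}\ell\,dt',\qquad\text{where }\ \p_t(y^\zeta-\zeta)=\LL y^\zeta,\quad y^\zeta(0)=0 .
$$
As $\|y^\zeta(t')\|_m\le Ce^{-ct'}|\zeta|$, it follows that
\begin{equation}\label{unif}
\|Q^\zeta(t)\|_8\le C|\zeta|\quad\text{for }t\in[0,1],\ T\ge2 .
\end{equation}

Take $0\le\varphi\in C_0^\infty(1,2)$ with unit integral, and let $\p_t\zeta_i^0=\dot\varphi a_i-\varphi\LL a_i$, with $a_i$ from Lemma~\ref{l2}. Then $y^{\zeta_i^0}=\varphi a_i$, so that $Q^{\zeta_i^0}$ is independent of $T$. If $t$ and the support of $\varphi$ are close to $1$, then $Q^{\zeta_i^0}(t)$ is close to $-e^{-\lambda}B_{a_i}^*\ell$ in $C^3$. Thus the matrix with rows $\JJ Q^{\zeta_i^0}$ is invertible on a closed cylinder $\CC_0\subset(0,1)\times G$ with non-empty interior.

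In the upper half of $\T$, the function $\p_t\zeta_i^0$ is a sum of second-order space derivatives of elements of $C_0^\infty((1,2)\times G)$. For the term $B(\bar\omega,a_i)$, this is because it equals $\operatorname{curl}\operatorname{div}(\bar u\otimes u_i+u_i\otimes\bar u)$, where $\bar u=\nabla^\perp\Delta^{-1}\bar\omega$ and $u_i=\nabla^\perp\tilde\psi_i$. By (N) and periodicity, $\zeta_i^0$ is therefore a uniform limit of paths admissible on $[1,2]$. In view of \eqref{unif}, we can fix such paths $\zeta_1,\dots,\zeta_4$, independent of $T$, for which the inverse of the matrix $(\JJ Q^{\zeta_i})$ is bounded on $\CC_0$ uniformly in $T$.

Let $F_i=\p_{\zeta_i}F$, and let $(P_i,Q_i)$ be the corresponding solutions of \eqref{adj}. By \eqref{reg} and the Schwarz lemma, $|\JJ Q_i-\JJ Q^{\zeta_i}|\le T^C\varpi$ on $\CC_0$. Hence we can fix $a\ge a'$ such that
\begin{equation}\label{inv}
\bigl|(\JJ Q_i)_{i\le4}^{-1}\bigr|\le C\quad\text{on $\CC_0$ whenever }\varpi<T^{-a}.
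\end{equation}
From now on the data are real, and $\varpi<T^{-a}$.

\smallskip
\emph{Step~4. A lower bound for second derivatives.} We claim that there is $b\ge1$ with the following property. For $0<s\le T^{-1}$, there is a deterministic set $\mathcal Z_s$ of at most $s^{-b}$ paths, admissible on $[0,1]$ and of cost at most $s^{-b}$, such that
\begin{equation}\label{nondeg}
\|z(1)\|\ge s\quad\Longrightarrow\quad\max_{i\le4,\ \chi\in\mathcal Z_s}|\p_\chi F_i|\ge s^b .
\end{equation}
Fix cylinders $\CC_3\Subset\CC_2\Subset\CC_1\Subset\CC_0$ and a small $\delta>0$. Let $\varrho_\delta$ be a standard mollifier at the scale $\delta$ in $(t,x)$. For each point $q$ of a $\delta$-net in $\CC_1$ and each $j,k\in\{1,2\}$, consider the time primitive of the odd extension of $\p_j\p_k\varrho_\delta(\cdot-q)$. By (N), it lies within $\delta$ of an admissible path $\chi$ of cost at most $\delta^{-C}$. There are at most $C\delta^{-3}$ such paths. By \eqref{dual}, \eqref{reg}, and Step~1,
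$$
\bigl|\p_\chi F_i-2\,\p_j\p_kP_i(q)\bigr|\le T^C\delta .
$$
Suppose that $|\p_\chi F_i|\le\delta$ for all these $\chi$ and all $i$. Then $|\nabla^2P_i|\le T^C\delta$ on $\CC_1$.

Put $\phi=\Delta^{-1}z$. Applying $\Delta$ to the first equation in \eqref{adj} and using \eqref{local}, we obtain
$$
\JJ Q_i\cdot\II\phi=(\p_t+A^*)\Delta P_i-\JJ P_i\cdot\II\Delta^{-1}v .
$$
The right-hand side is a differential operator of order two applied to $\nabla^2P_i$, with coefficients bounded in $C^1_x$. Its convolution with $\varrho_\eta$ is thus at most $T^C\delta\eta^{-2}$ on $\CC_2$. The left-hand side is Lipschitz in $(t,x)$ with constant $T^C$. Taking $\eta=\delta^{1/3}$, we get $|\JJ Q_i\cdot\II\phi|\le T^C\delta^{1/3}$ on $\CC_2$. By \eqref{inv}, the same bound holds for $|\nabla\phi|$. Since $\phi$ is bounded in $C^3_x$, interpolation gives $|z|\le T^C\delta^{1/6}$ on $\CC_3$, and Lemma~\ref{l3} yields $\|z(1)\|\le T^C\delta^{1/6}$. As $T\le s^{-1}$, this is less than $s$ if $\delta$ is a sufficiently large fixed power of $s$. The claim follows.

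\smallskip
\emph{Step~5. Conclusion.} Let $\Phi$ be a complex function on the convex set $\mathcal O=\{|\xi|<T^{-a}\}$, with second derivative bounded by $T^C$. Let $\zeta$ be admissible on $[0,2]$, with cost at most one. We show that, for $\sigma,\sigma'\in(0,1]$,
\begin{equation}\label{ball}
\IP\bigl\{\e W\in\mathcal O,\ |\Phi(\e W)|\le\sigma',\ |\p_\zeta\Phi(\e W)|\ge\sigma\bigr\}\le T^C\e^{-1}\sigma^{-2}\sigma' .
\end{equation}
We may assume that the cost equals one. Then $\e W=\mathsf x\zeta+W'$, where $\mathsf x$ has the law $N(0,\e^2)$ and is independent of $W'$. Fix $W'$. The values of $\mathsf x$ for which $\e W\in\mathcal O$ form an interval. Cut it by a grid of step $\sigma T^{-C}$, so that $\p_\zeta\Phi$ varies by at most $\sigma/2$ on each piece. If a piece contains a point with $|\p_\zeta\Phi|\ge\sigma$, then some real projection of $\Phi$ has derivative at least $\sigma/2$ on it. The set $\{|\Phi|\le\sigma'\}$ then has measure at most $4\sigma'/\sigma$ in this piece. The maxima of the Gaussian density over the pieces add up to at most $T^C\sigma^{-1}+2\e^{-1}$. This proves \eqref{ball}.

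Apply \eqref{ball} with $\Phi=F_i$, $\zeta=s^b\chi$, $\sigma=s^{2b}$, and $\sigma'=s^{K_1}$, and sum over $i\le4$ and $\chi\in\mathcal Z_s$. If $K_1$ is large, \eqref{nondeg} gives
$$
\IP\bigl\{\e W\in\mathcal O,\ \|z(1)\|\ge s,\ \max_i|F_i|\le s^{K_1}\bigr\}\le s/2 .
$$
Next apply \eqref{ball} to $\Phi=F$ and the normalised paths $\zeta_i$. If $K$ is large, we get
$$
\IP\bigl\{\e W\in\mathcal O,\ \max_i|F_i|\ge s^{K_1},\ |F|\le\|\ell\|s^K\bigr\}\le s/2 .
$$
Since $|F|\le\|\ell\|e^{-\gamma T}\|z(T)\|$, the proposition follows.
\end{proof}

For integers $k\ge0$ and $T\ge2$, let $\Gamma(k,T)$ be the event on which
\begin{gather*}
\sup_{k\le t\le k+2}\|v(t)-\bar\omega\|_m<T^{-a},\qquad\|w(k+1)\|_m<T^{-a}e^{-\gamma T},\\
\sup_{0\le t\le T}\e\|W(k+1+t)-W(k+1)\|_{m+2}<T^{-a}.
\end{gather*}
We denote by $\mathcal F_t$ the filtration of the Brownian motions.

\begin{corollary}\label{c1}
Let $\omega_0\in H^1\setminus H_o$. Inequality \eqref{key} holds on $\Gamma(k,T)$ with a random variable $Y=Y_{k,T}\ge0$ such that $\IP\{Y>x\mid\mathcal F_k\}\le e^{-x}$ for $x\ge0$.
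\end{corollary}

\begin{proof}
On $\Gamma(k,T)$, smoothing for \eqref{weq} gives $\|w(k+1)\|_m\le C\|w(k)\|$, and Lemma~\ref{l1} gives $\|w(t)\|\ge e^{-C\NN(k)}\|w(k)\|$ on $[k,k+2]$. Hence
$$
\|w(k+1)\|_m\ge e^{-C\NN(k)}\|w(k)\|,\qquad\|w(k+2)\|\ge e^{-C\NN(k)}\|w(k+1)\|_m .
$$
Condition on $\mathcal F_{k+1}$ and apply Proposition~\ref{p1} with $s=\e T^{-1}e^{-C\NN(k)-x}$. Outside a subset of $\Gamma(k,T)$ of conditional probability at most $e^{-x}$, we obtain $X(k,k+T+1)\le-\gamma T+K\log s^{-1}+C\NN(k)$. This is \eqref{key} with $Y=x$.
\end{proof}

\subsection{Bound for the frequency}
\begin{proposition}\label{p2}
There are an integer $\tau\ge1$ and a number $\rho>0$ such that, for all small $\e>0$ and all $\omega_0\in H^1\setminus H_o$,
\begin{equation}\label{lyap}
\|\Psi(\tau)\|_{L^4(\IP)}\le\tfrac12\Psi(0)+C|\log\e|+C\|\omega_0\|_1^2\,\one_{\{\|w_0\|>\rho\}} .
\end{equation}
\end{proposition}

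\begin{proof}
We choose $T$, $\tau$, $\rho$, and the bound on $\e$, in this order. If $\kappa e^{-c_0\tau}\le1$, then \eqref{e1}, \eqref{d1}, and \eqref{e4} imply that
\begin{equation}\label{rough}
\|\Psi(\tau)\|_{L^8(\IP)}\le\Psi(0)\exp\bigl(C_3\tau-\|\omega_0\|^2\bigr).
\end{equation}
This proves \eqref{lyap} when $\|\omega_0\|^2\ge C_3\tau+1$. It also does so when $\|\omega_0\|^2\le C_3\tau+1$ and $\|w_0\|>\rho$, because then $\NN(0)\le\rho^{-2}\|\omega_0\|_1^2$. So assume that $\|\omega_0\|^2\le C_3\tau+1$ and $\|w_0\|\le\rho$.

Let $k_0=\lceil\sqrt\tau\,\rceil$. By \eqref{e1}, the solution with $\e=0$ issued from $v_0$ enters a fixed ball of $H$ by a time of order $\log\tau$. By (S) and continuity, if $\tau$ is large compared with $T$, this solution stays within $T^{-a}/2$ of $\bar\omega$ in $H^m$ for $t\ge k_0$. Put
$$
\Omega_0=\bigl\{\e\|W(t)\|_{m+2}\le\rho\ \text{ for }t\le\tau+T+1\bigr\}.
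$$
By continuity, we can take $\rho$ so small that the following holds on $\Omega_0$. All the events $\Gamma(k,T)$ with $k_0\le k\le\tau$ occur, we have $\|\omega(t)-\bar\omega\|_m\le1$ on $[k_0,\tau+T+1]$, and, by \eqref{d1} and \eqref{e4} with $\e=0$,
\begin{equation}\label{trans}
\NN(k_0)\le2e^{C_2k_0}\Psi(0).
\end{equation}

We argue on $\Omega_0$. On the interval $[k_0,\tau+T+1]$, Lemma~\ref{l1} gives
$$
\NN(j+1)\le C\int_j^{j+1}\NN\,dt,\qquad\int_s^t\NN\,dr\le C\bigl(X(s,t)+t-s\bigr).
$$
Let $Z=T+|\log\e|+\max_{k\le\tau}Y_{k,T}$. By Corollary~\ref{c1},
\begin{equation}\label{sum}
\sum_{j=1}^T\NN(k+j)\le C_4\bigl(\NN(k)+Z\bigr)\quad\text{for }k_0\le k\le\tau,
\end{equation}
where $C_4$ depends on neither $T$ nor $\tau$. Fix $T\ge2C_4$. Then, for each such $k$, there is an integer $k'\in(k,k+T]$ with $\NN(k')\le\frac12(\NN(k)+Z)$. Starting from $k_0$ and repeating this step, we reach an integer $k_*\in[\tau-T,\tau)$ after at least $N=(\tau-k_0)/T-1$ steps. Thus $\NN(k_*)\le2^{-N}\NN(k_0)+Z$. Using \eqref{sum} with $k=k_*$, and then \eqref{trans}, we get
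$$
\Psi(\tau)\le C_5\bigl(2^{-N}e^{C_2k_0}\Psi(0)+Z\bigr)\quad\text{on }\Omega_0,
$$
with $C_5$ independent of $\tau$. Fix $\tau$ so large that $C_52^{-N}e^{C_2k_0}\le\frac14$. We have $\|Z\|_{L^4(\IP)}\le C|\log\e|$. Finally, by \eqref{rough}, for small $\e$,
$$
\|\Psi(\tau)\one_{\Omega_0^c}\|_{L^4(\IP)}\le\IP(\Omega_0^c)^{1/8}e^{C_3\tau}\Psi(0)\le\tfrac14\Psi(0).\qedhere
$$
\end{proof}

\subsection{Persistence}
We now prove Theorem~\ref{t1}. Fix a small $\e>0$, and assume first that $\omega_0\in H^1\setminus H_o$. Denote by $\omega_k,w_k,\Psi_k$ the values at time $k\tau$. By \eqref{lyap}, \eqref{e3}, and the Markov property,
\begin{equation}\label{four}
\sup_k\E\Psi_k^4<\infty .
\end{equation}
By \eqref{e3}, the averages of the laws of $\omega_1,\dots,\omega_N$ form a tight sequence. Let $\mu$ be its limit along a subsequence $N_j$. The measure $\mu$ is invariant for the evolution over time $\tau$. We shall show that $\theta:=\mu(H_o)$ is zero.

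For a bounded sequence $(b_k)$, let $\MM b_k$ be a fixed Banach limit of $N_j^{-1}\sum_{k\le N_j}b_k$ as $j\to\infty$. The functional $\MM$ is linear, positive, and invariant under shifts of $k$. For $0<\delta<\rho$, set
\begin{gather*}
l=\lceil\log^2\e\rceil,\qquad T=l\tau-1,\\
\cA_k=\{\|w_k\|\le\delta\},\qquad\Gamma_k=\Gamma(k\tau,T),\qquad X_k=X(k\tau,(k+l)\tau).
\end{gather*}
Below, $o(1)$ refers to the limit $\delta\to0$ with $\e$ fixed.

\smallskip
\emph{Step~1. Crossings of the level $\delta$ are rare.} The portmanteau theorem gives $\MM\IP(\cA_k)=\theta+o(1)$. For a fixed $j$, the Feller property implies that the averaged laws of $(\omega_k,\omega_{k+j})$ converge to the law of this pair under $\mu$. Since $H_o$ is invariant, we get $\MM\IP(\cA_k\cap\cA_{k+j})\ge\theta$. Consequently,
\begin{equation}\label{cross}
\MM\IP(\cA_k\triangle\cA_{k+j})=o(1).
\end{equation}

\smallskip
\emph{Step~2. The frequency near $H_o$.} By \eqref{lyap},
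$$
\E(\Psi_{k+1}^2\one_{\cA_k})\le\tfrac12\E(\Psi_k^2\one_{\cA_k})+C\IP(\cA_k)\log^2\e .
$$
We apply $\MM$. By \eqref{four} and \eqref{cross}, replacing $\cA_k$ with $\cA_{k+1}$ on the left creates an error $o(1)$. Hence
\begin{equation}\label{freq}
\MM\E(\Psi_k^2\one_{\cA_k})\le C\theta\log^2\e+o(1).
\end{equation}

\smallskip
\emph{Step~3. The events $\Gamma_k$ are likely.} We claim that
\begin{equation}\label{likely}
\MM\IP(\cA_k\setminus\Gamma_k)\le\theta e^{-1/\e}+o(1).
\end{equation}
The restriction of $\mu$ to $H_o$ is invariant. Letting $t\to\infty$ in \eqref{e1} and using Chebyshev's inequality, we see that it gives mass at most $\theta e^{-c_0/\e^2}$ to the set $\{\|\omega\|^2\ge C_0+1\}$. Therefore
$$
\MM\IP\bigl(\cA_k\cap\{\|\omega_k\|^2\ge C_0+1\}\bigr)\le\theta e^{-c_0/\e^2}+o(1).
$$
Let $\Omega_k'$ be the event that $\e\|W(k\tau+t)-W(k\tau)\|_{m+2}\le\e^{1/4}$ for $0\le t\le2l\tau$. It is independent of $\mathcal F_{k\tau}$, and its complement has probability at most $C\exp(-c\e^{-3/2}/T)$.

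Suppose that $\|\omega_k\|^2\le C_0+1$ and that $\Omega_k'$ occurs. Let $\bar\omega+y(t)$ be the odd solution issued from $v(k\tau)$ and driven by the same noise, with $t$ counted from $k\tau$. By (S) and continuity, $y$ enters any prescribed neighbourhood of zero in $H^m$ at a fixed time, provided that $\e$ is small. After that time, Duhamel's formula for the first equation in \eqref{sys} with $r=0$ gives $\|y(t)\|_m\le C(e^{-ct}+\e^{1/4})$. For $l\tau\le t\le2l\tau$, this is less than $T^{-a}/2$. By continuity, if $\delta$ is small and $\cA_k$ also occurs, then so does $\Gamma_{k+l}$. Thus $\MM\IP(\cA_k\setminus\Gamma_{k+l})\le\theta e^{-1/\e}+o(1)$, and \eqref{likely} follows from \eqref{cross}.

\smallskip
\emph{Step~4. Balance of growth.} Let $\Lambda_k=\log^+(\delta/\|w_k\|)$. By \eqref{crude} and \eqref{four}, the variables $\Lambda_k$ are integrable, and $\sup_k\E X_k^2<\infty$. Moreover,
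$$
|\Lambda_{k+l}-\Lambda_k-X_k\one_{\cA_k}|\le|X_k|\one_{\cA_k\triangle\cA_{k+l}} .
$$
Since $\Lambda_k\ge0$, telescoping gives $\MM\E(\Lambda_{k+l}-\Lambda_k)\ge0$. By \eqref{cross}, it follows that
\begin{equation}\label{lower}
\MM\E(X_k\one_{\cA_k})\ge o(1).
\end{equation}
On the other hand, Corollary~\ref{c1}, \eqref{freq}, and \eqref{likely} give
$$
\MM\E(X_k\one_{\cA_k\cap\Gamma_k})\le\theta\bigl(-\gamma T(1-e^{-1/\e})+C|\log\e|\bigr)+o(1).
$$
By the Cauchy--Schwarz inequality, \eqref{crude}, \eqref{freq}, and \eqref{likely},
$$
\MM\E(|X_k|\one_{\cA_k\setminus\Gamma_k})\le\theta\,e^{CT}|\log\e|\,e^{-1/(2\e)}+o(1).
$$
Since $T$ is of order $\log^2\e$, the sum of these two bounds is at most $-\frac12\gamma T\theta+o(1)$ for $\e\le\e_0$, where $\e_0$ does not depend on $\omega_0$ or $\mu$. Comparing with \eqref{lower} and letting $\delta\to0$, we conclude that $\theta=0$.

\smallskip
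\emph{Step~5. Completion of the proof.} Every limit point of the averaged laws gives zero mass to $H_o$. By tightness,
$$
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\sum_{k=1}^N\IP\{\|w_k\|\le\delta\}=0 .
$$
By \eqref{crude} and \eqref{four}, uniformly in $k$ and $t\in[0,\tau]$,
$$
\IP\{\|w(k\tau+t)\|\le\delta^2\}\le\IP\{\|w_k\|\le\delta\}+O(|\log\delta|^{-1}).
$$
This proves \eqref{pers}, as well as its analogue for averages over integer times. The Bogolyubov--Krylov argument now gives a stationary measure $\mu_1$ with $\mu_1(H_o)=0$. The same argument applied to an odd initial function gives $\mu_0$.

Finally, let $\omega_0\in H\setminus H_o$. Then $\omega(t)\in H^1\setminus H_o$ for small $t>0$, and hence for $t=1$ by Lemma~\ref{l1}. So \eqref{pers} follows from the Markov property, Fatou's lemma, and dominated convergence. \qed

\subsection{Proof of Theorem~\ref{t2}}
We first find a thin jet that satisfies (S) and (U). We then show that a force supported in $D$ creates nearly the same jet when the mean velocity is large. The last step constructs the noise.

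\smallskip
\emph{Step~1. Stability of a jet in $H_o$.} Let $\delta>0$ be small, with $[-\delta,\delta]^2\subset D$. Take a smooth even function $U_0(x_2)$, supported in $[-\delta,\delta]$, such that $0\le U_0\le5/(2\delta)$ and $\int U_0\,dx_2=4$. Put
$$
U=U_0-2/\pi,\qquad\omega^*=-\nu U',\qquad\LL_0=\nu\Delta-B_{\omega^*}.
$$
Thus $\omega^*$ is the vorticity of the zero-mean flow $(\nu U,0)$. Let $y=\Delta\phi$ be odd. Since $\p_1\phi$ vanishes at $x_2=0$, we have $|\p_1\phi|^2\le x_2\int_0^\delta|\p_1\p_2\phi|^2dx_2$ for $0<x_2<\delta$. Together with $\|\p_1\p_2\phi\|\le\frac12\|y\|$, this gives $\|U_0\p_1\phi\|^2\le\frac{25}{32}\|y\|^2$. Hence
\begin{equation}\label{energy}
-\langle\phi,\LL_0y\rangle=-\nu\|y\|^2-\nu\langle U_0\p_1\phi,y\rangle\le-\tfrac\nu{10}\|y\|^2 .
\end{equation}
The left-hand side is the scalar product of $y$ and $\LL_0y$ in $H^{-1}$. So $e^{t\LL_0}$ decays exponentially on odd functions.

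\smallskip
\emph{Step~2. Instability in $H_e$.} This is the classical long-wave instability of shear flows~\cite{MS,DF}. We give a proof, since we need uniformity in $\delta$. Let $\alpha=1/L$, $\p=\p_2$, and $\Delta_\alpha=\p^2-\alpha^2$. Denote by $[\,\cdot\,]$ the mean in $x_2$, and let $\Pi=1-[\,\cdot\,]$. The function $e^{i\alpha x_1}\Delta_\alpha\phi(x_2)$ is an eigenfunction of $\LL_0$ with the eigenvalue $\nu\alpha^2\Lambda$ if
$$
\alpha^2\Lambda\Delta_\alpha\phi=\Delta_\alpha^2\phi-i\alpha\mathcal R\phi,\qquad\mathcal R\phi:=U\Delta_\alpha\phi-U''\phi=2(U\phi')'-(U\phi)''-\alpha^2U\phi .
$$
We seek $\phi=1+\alpha\sigma$ with $\sigma$ even and $[\sigma]=0$. The mean and the zero-mean part of the equation read
$$
\Lambda=-1-i[U\sigma],\qquad\sigma=i(\Delta_\alpha^2-\alpha^2\Lambda\Delta_\alpha)^{-1}\Pi\mathcal R(1+\alpha\sigma).
$$
Since $\|U\|_{L^1}\le8$, the norm of $\p^{-4}\Pi\mathcal R$ in $C^1$ is bounded by an absolute constant. For bounded $\Lambda$, we also have $(\Delta_\alpha^2-\alpha^2\Lambda\Delta_\alpha)^{-1}=(1+O(\alpha^2))\p^{-4}$ on zero-mean functions. Hence, for $\alpha$ below an absolute constant, the contraction principle in $C^1$ gives a solution $\sigma=-i\p^{-2}U+O(\alpha)$. Then $\Lambda=-1+[(\p^{-1}U)^2]+O(\alpha)$. The function $\p^{-1}U$ is bounded, and outside $[-\delta,\delta]$ it coincides with the sawtooth function having a jump of height $4$. Thus $[(\p^{-1}U)^2]=\frac43+O(\delta)$. It follows that $\operatorname{Re}\Lambda>0$ if $L\ge L_0$ and $\delta$ is small.

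\smallskip
\emph{Step~3. Localisation of the force.} Take a smooth function $\chi(x_1)$ with mean value one and support in $[-\delta,\delta]$. Set $f=(-\nu^2\chi U'',0)$. This field has zero mean and is supported in $D$. Its curl has the form $h=-\nu\Delta\omega^*+\p_1h_1$ with a smooth odd $h_1$. Let $\LL_V=\LL_0-V\p_1$. The function $\bar\omega=\omega^*+V^{-1}h_1+y$ is a steady state if
$$
\LL_Vy=-V^{-1}\LL_0h_1+\tfrac12B(V^{-1}h_1+y,V^{-1}h_1+y).
$$
Since $\LL_0$ commutes with translations in $x_1$, we have $e^{t\LL_V}=e^{-Vt\p_1}e^{t\LL_0}$. The norms of this semigroup thus do not depend on $V$. By Step~1, $\LL_V^{-1}:H^{m-1}\to H^m$ is bounded on odd functions uniformly in $V$. For large $V$, the contraction principle gives an odd steady state with $\|\bar\omega-\omega^*\|_m=O(V^{-1})$. It is smooth by elliptic regularity.

The term $V\p_1y$ does not contribute to the $H^{-1}$ balance, and neither does $B(y,y)$. Hence \eqref{energy} holds for $\LL=A-B_{\bar\omega}$ with $\nu/20$ in place of $\nu/10$. Odd perturbations of $\bar\omega$ therefore decay exponentially in $H^{-1}$, both for the linearised and for the nonlinear equation. Together with parabolic smoothing, this proves (S).

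Take $V\in2\pi L\Z$. Then $e^{\LL_V}=e^{\LL_0}$, and Duhamel's formula gives $e^{\LL}=e^{\LL_0}+O(V^{-1})$ in the operator norm of $H^m$. By Step~2, the compact operator $e^{\LL_0}$ has an eigenvalue of modulus greater than one on even functions. The same is true of $e^\LL$ for large $V$, which proves (U).

\smallskip
\emph{Step~4. The noise.} Take a disc $G$ and a function $\chi_0\in C_0^\infty(D\cap\{x_2>0\})$ equal to one on $G$. Let $\{e_j\}$ be the real trigonometric basis of $L^2(\T)$, ordered by frequency, so that $\|e_j\|_{C^{14}}\le Cj^7$. Denote by $\hat g_1,\hat g_2,\dots$ the odd extensions of the functions $j^{-8}\p_i\p_k(\chi_0e_j)$, listed in order of increasing $j$. They are curls of zero-mean fields supported in $D$, and $\sum_k\|\hat g_k\|_{m+2}^2<\infty$. Let $\phi$ be as in (N), with $n$ large. Expanding $\phi=\chi_0\phi$ in a Fourier series, we get
$$
\widetilde{\p_i\p_j\phi}=\sum_kc_k(t)\hat g_k,\qquad\sum_kk\|c_k\|_{C^1}\le C .
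$$
Thus the autonomous noise with $g_k=\hat g_k$ satisfies (N).

To obtain a scalar noise, set $N_{lk}=8^l(2^l+k)$ for $1\le k\le2^l$, and
$$
g_1(t)=\sum_{l\ge1}4^{-l}\sum_{k\le2^l}\hat g_k\cos(2\pi N_{lk}t).
$$
Each $N_{lk}$ differs from all the other frequencies by at least $8^l$. Given $l$, take $c(t)=2\cdot4^l\sum_{k\le2^l}c_k(t)\cos(2\pi N_{lk}t)$. The product $c\,g_1$ equals $\sum_{k\le2^l}c_k\hat g_k$ plus terms oscillating with frequencies at least $8^l$. The amplitudes of these terms have total norm at most $C4^l$ in $C^1([0,1],H^{m+2})$. Integrating by parts in time, we see that $\int_0^tc\,g_1\,ds$ approximates the required primitive within $C2^{-l}$, at the cost $C4^l$. This is (N). \qed

\subsection{Proofs of Lemmas~\ref{l2} and~\ref{l3}}\label{s36}
We use the Carleman estimates of Fursikov and Imanuvilov on the torus~\cite{FI}; see also~\cite{LL}. Let $G'\subset\T$ be an open disc, and let $J=(t_1,t_2)$. There are a smooth negative function $\eta$ on $\T$ and a constant $C$ with the following two properties. For all large $\sigma$ and all $\phi$ with two derivatives in $L^2$,
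\begin{equation}\label{car1}
\int_\T\bigl(\sigma^3|\phi|^2+\sigma|\nabla\phi|^2\bigr)e^{2\sigma\eta}\le C\int_\T|\Delta\phi|^2e^{2\sigma\eta}+C\int_{G'}\sigma^3|\phi|^2e^{2\sigma\eta}.
\end{equation}
If $\sigma=\sigma(t)=\sigma_0/((t-t_1)(t_2-t))$ with $\sigma_0$ large, and $z$, $\p_tz$, $\nabla^2z$ belong to $L^2(J\times\T)$, then
\begin{equation}\label{car2}
\int_{J\times\T}\bigl(\sigma^3|z|^2+\sigma|\nabla z|^2\bigr)e^{2\sigma\eta}\le C\int_{J\times\T}|\p_tz-\nu\Delta z|^2e^{2\sigma\eta}+C\int_{J\times G'}\sigma^3|z|^2e^{2\sigma\eta}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l2}]
We first show that $(\p_1^2-\p_2^2)\ell$ and $\p_1\p_2\ell$ do not both vanish identically in $G$. Suppose that they do. Then all third derivatives of $\ell$ vanish in $G$. By \eqref{local},
$$
(A^*-\lambda)\Delta\ell=\JJ\ell\cdot\II\Delta^{-1}\bar\omega .
$$
Since $\lambda\ne0$, we get $\Delta\ell=0$ in $G$, so that $\nabla\ell$ equals a constant vector $\mathbf c$ there. The vector function $\mathbf f=(\Delta\ell,\nabla\ell-\mathbf c)$ vanishes in $G$ and satisfies $|\Delta\mathbf f|\le C(|\mathbf f|+|\nabla\mathbf f|)$ on $\T$. By \eqref{car1}, $\mathbf f\equiv0$. Hence $\ell=0$, which is a contradiction.

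We can thus choose $x_0\in G$ such that the polynomial
$$
b(k)=2(k_1^2-k_2^2)\,\p_1\p_2\ell(x_0)-2k_1k_2\,(\p_1^2-\p_2^2)\ell(x_0)
$$
is not zero. Write $\vartheta_\psi=B^*_{\Delta\tilde\psi}\ell$. If the lemma is false, there is $d\in\mathbb C^4\setminus\{0\}$ such that $d\cdot\JJ\vartheta_\psi(x_0)=0$ for all real, and hence all complex, $\psi\in C_0^\infty(G)$. Take $\psi=\chi(x)e^{iNk\cdot(x-x_0)}$, where $\chi\in C_0^\infty(G)$, $\chi(x_0)=1$, and $k\ne0$ belongs to the dual lattice of $\T$. By \eqref{local}, $\Delta\vartheta_\psi=\JJ\ell\cdot\II\tilde\psi$. For any smooth function $a$, expansion in a Fourier series and dominated convergence show that, uniformly in $x$,
$$
e^{-iNk\cdot x}\p_i\p_j\Delta^{-1}(ae^{iNk\cdot x})\to k_ik_j|k|^{-2}a\quad\text{as }N\to\infty .
$$
The reflected part of $\tilde\psi$ vanishes near $x_0$, and so it does not contribute to the leading terms there. Therefore
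$$
\p_j\Delta\vartheta_\psi(x_0)=iN^3\bigl(k_jb(k)+o(1)\bigr),\qquad\p_i\p_j\vartheta_\psi(x_0)=N^2\bigl(k_ik_j|k|^{-2}b(k)+o(1)\bigr).
$$
The terms of order $N^3$ give $(d_1k_1+d_2k_2)b(k)=0$ for all $k$, so that $d_1=d_2=0$. The terms of order $N^2$ then give $d_3=d_4=0$. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l3}]
Choose $J\times G'\subset\CC$. Let $\phi$ be $\Delta^{-1}z$ minus its mean value over $G'$. We have $|\p_tz-\nu\Delta z|\le C(|\nabla z|+|\nabla\phi|)$. Insert this in \eqref{car2}, and estimate $\nabla\phi$ at each time by \eqref{car1} with $\sigma=\sigma(t)$. For a large fixed $\sigma_0$, the integrals over $J\times\T$ on the right are absorbed, and we obtain
$$
\int_{J\times\T}\sigma^3|z|^2e^{2\sigma\eta}\le C\int_{J\times G'}\sigma^3\bigl(|z|^2+|\phi|^2\bigr)e^{2\sigma\eta}.
$$
The weight $\sigma^3e^{2\sigma\eta}$ is bounded, and it is bounded away from zero on the middle third of $J$. It remains to use the Poincar\'e inequality in $G'$ and the energy estimate $\|z(1)\|\le C\|z(t)\|$ for $t\le1$.
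\end{proof}

\end{document}
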